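\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,body={160mm,235mm},centering]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bJ}{\mathbf J}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[The Coulomb logarithm for Langevin particles]{Langevin particles with Coulomb interaction: the Coulomb logarithm and the Landau correction to the mean-field limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ particles in $\R^3$ with the exact repulsive Coulomb force, independent initial data and a fixed noise in velocity. On a short time interval independent of $N$, we prove that the first correction to the Vlasov--Poisson--Fokker--Planck limit has size $\log N/N$ and is generated by the Landau collision operator, with the constant predicted by Landau. The expansion holds in total variation. It gives the exact rate of propagation of chaos, and its proof also yields a central limit theorem.
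\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Framework}
We consider the particle system
\begin{equation}\label{main}
dX^i_t=V^i_t\,dt,\qquad dV^i_t=\frac1N\sum_{j\ne i}K(X^i_t-X^j_t)\,dt+\sqrt{2\sigma}\,dB^i_t,\qquad K(x)=\frac{x}{|x|^3},
\end{equation}
where $1\le i\le N$, $\sigma>0$ is fixed and the $B^i$ are independent Brownian motions in $\R^3$. The initial states $Z^i_0=(X^i_0,V^i_0)$ are independent of each other and of the noise, with common density $f_0$. We write $f_{N,k}(t)$ for the law of $(Z^1_t,\dots,Z^k_t)$. The mean-field limit of \eqref{main} is the Vlasov--Poisson--Fokker--Planck equation
\begin{equation}\label{VPFP}\tag{\textbf{VPFP}}
\cP f=0,\qquad \cP:=\partial_t+v\cdot\nabla_x+E\cdot\nabla_v-\sigma\Delta_v,\qquad E:=K\star\rho_f,\qquad \rho_f:=\int f\,dv .
\end{equation}

Kinetic theory also predicts the next term. In the scaling \eqref{main} the Debye length is of order $1$, and two particles deflect each other strongly at distance $1/N$. According to Landau \cite{Lan}, the encounters at all intermediate distances should add $\frac{\log N}{N}Q(f)$ to the right-hand side of \eqref{VPFP}, where
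\begin{equation}\label{landau}\tag{\textbf{L}}
\begin{gathered}
Q(f):=\dv_v\cQ(f),\qquad \mathsf a(w):=\frac{2\pi}{|w|}\Big(\mathrm{Id}-\frac{w\otimes w}{|w|^2}\Big),\\
\cQ(f)(x,v):=\int\mathsf a(v-v_*)\,(\nabla_v-\nabla_{v_*})\big[f(x,v)f(x,v_*)\big]\,dv_* .
\end{gathered}
\end{equation}
The factor $\log N$ is the \emph{Coulomb logarithm}. The classical derivations \cite{Lan,Bog} obtain it by neglecting three-particle correlations and cutting off a divergent integral by hand. The problem we address is to deduce this term from the particle dynamics.

Much is now known about the leading order. Bresch, Jabin and Soler \cite{BJS} derived \eqref{VPFP} for short times in dimension two, with a partial result in dimension three which was completed by Feng and Wang \cite{FW}. Estimates in total variation for Riesz forces are given by Jiang and Wu \cite{JW}, and propagation of chaos uniformly in time is the subject of \cite{UT}. For small or zero noise we refer to \cite{BDJ,DJ2,NN} and to the recent preprint \cite{VP} on dilute data.

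The next order is known for milder forces. The optimal rate is then $1/N$, see Lacker \cite{Lac}. The correction of that size was justified by Duerinckx \cite{Due} for smooth forces without noise, and by Hess-Childs and Rowan \cite{HR} for diffusions with bounded interaction. The closest earlier result is that of Duerinckx and Jabin \cite{DJ1}, who treat square integrable kernels in the presence of noise. The Coulomb force in $\R^3$ is not locally square integrable, and no logarithm occurs in these works. The Landau operator has been obtained in the weak coupling limit, for smooth potentials, through a consistency result \cite{BPS} and from a truncated hierarchy \cite{Win}. To our knowledge, the term $\frac{\log N}NQ(f)$ has not been derived from a system of $N$ interacting point charges, with or without noise. We derive it here for \eqref{main}.

Part of our argument resembles an idea used by Chaudru de Raynal, Jabir and Menozzi \cite{CJM} for the well-posedness of McKean--Vlasov equations with distributional kernels. They let the regularity inherited from the initial law pay for the singularity of the kernel, through a convolution inequality, and close the resulting quadratic estimate in short time with a time-dependent weight. At the critical index they use the divergence of the kernel to move a derivative onto the density. Similar steps appear in our estimate of the difference between the BBGKY hierarchy and an approximate solution. The Coulomb force is critical for the norms we use, and the logarithmic failure of the convolution inequality is the Coulomb logarithm.

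\medskip
\noindent\textbf{Organization of the paper.} The results are stated in Section \ref{sec_results} and the strategy is described in Section \ref{sec_strategy}. Section \ref{sec_tools} contains the weighted estimates. In Section \ref{sec_hierarchy} we reduce the hierarchy to a two-particle equation, from which the Landau operator is extracted in Section \ref{sec_landau}. Section \ref{sec_cons} deals with the rate and the fluctuations. Two elementary lemmas are proved in the appendices.

\subsection{Main results}\label{sec_results}\,

\noindent\textbf{Data.} For $z=(x,v)\in\R^6$ we set $h(z):=(1+|x|^2)^{1/2}+|v|^2/2$.

\smallskip
\noindent\textbf{Assumption (I).} The probability density $f_0$ is smooth, and there is $b>0$ such that $|\partial^\alpha f_0|\le C_\alpha e^{-2bh}$ for every multi-index $\alpha$.

\smallskip
Under \textbf{(I)} there are $T_0\in(0,1]$ and a classical solution of \eqref{VPFP} with datum $f_0$ such that
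\begin{equation}\label{freg}
|\partial_z^\alpha f(t,z)|\le Ce^{-3bh(z)/2},\qquad |\alpha|\le4,\quad t\le T_0,
\end{equation}
see Appendix \ref{app_limit}. The response of \eqref{VPFP} to the Landau term is the solution $g$ of the linearized equation
\begin{equation}\label{lin}
(\cP+\cB)g=Q(f),\qquad g(0)=0,\qquad \cB u:=(K\star\rho_u)\cdot\nabla_vf .
\end{equation}
This equation is well posed in a weighted $L^2$ space, see the end of Section \ref{sec_tools}.

\begin{thm}[Landau correction]\label{thm_main}
Assume \textup{\textbf{(I)}}. There exists $T=T(f_0,\sigma)\in(0,T_0]$ such that, for every $k\ge1$,
\[
\lim_{N\to\infty}\ \sup_{t\le T}\ \Big\|\frac N{\log N}\big(f_{N,k}(t)-f(t)^{\otimes k}\big)-\sum_{i=1}^kg(t,z_i)\prod_{j\ne i}f(t,z_j)\Big\|_{L^1(\R^{6k})}=0 .
\]
\end{thm}

\begin{thm}[Exact rate and fluctuations]\label{thm_cons}
Assume \textup{\textbf{(I)}} and let $T$ be as above.
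\begin{itemize}
\item[(i)] For $t\le T$, $\frac N{\log N}\|f_{N,1}(t)-f(t)\|_{L^1}\to\|g(t)\|_{L^1}$. If $Q(f_0)\not\equiv0$, the limit is positive for all small $t>0$.
\item[(ii)] Let $\mu^N_s:=\frac1N\sum_i\delta_{Z^i_s}$, $t\le T$ and $\varphi_t\in C_c^\infty(\R^6)$. Let $(\varphi_s)_{s\le t}$ solve
\begin{equation}\label{backward}
(\partial_s+v\cdot\nabla_x+E\cdot\nabla_v+\sigma\Delta_v)\varphi_s+\int K(x'-x)\cdot\nabla_v\varphi_s(z')f(s,z')\,dz'=0 .
\end{equation}
Then $\sqrt N\langle\mu^N_t-f(t),\varphi_t\rangle$ converges in law to a centered Gaussian variable with variance $\operatorname{Var}_{f_0}(\varphi_0)+2\sigma\int_0^t\langle f(s),|\nabla_v\varphi_s|^2\rangle\,ds$.
\end{itemize}
\end{thm}

\noindent\textbf{Comments on the results.}
\begin{itemize}
\item[$\circ$] The force has no cutoff, the hierarchy is not truncated, and the initial data are exactly independent. They need not be close to equilibrium. The lower cutoff $1/N$ in the Coulomb logarithm is produced by the dynamics.
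\item[$\circ$] The rate $1/N$ is false for the Coulomb force. By Pinsker's inequality, so is the bound $O(N^{-2})$ on the relative entropy of a marginal, proved in \cite{Lac} for milder interactions.
\item[$\circ$] The logarithm appears in the mean of $\mu^N$ but not in its Gaussian fluctuations. Central limit theorems for less singular kernels can be found in \cite{DJ1,DJ2,HZZ}.
\item[$\circ$] The result has two limitations. The noise is fixed, and the time $T$ is short, as in \cite{BJS,CJM}. We do not derive the Landau equation on the time scale $N/\log N$, where collisions would have an effect of order one.
\end{itemize}

\subsection{Mollified system and strategy of the proof}\label{sec_strategy}
Set $\eps:=1/N$, with $N$ large. To work with smooth coefficients we change the force at distances which the particles are unlikely to reach. Let $\phi$ be the convolution of $|x|^{-1}$ with a smooth radial probability density supported in $\{|x|\le\eps^3\}$, and let $K^\eps:=-\nabla\phi$. With $\hat x:=x/|x|$, Newton's theorem gives
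\begin{equation}\label{newton}
\phi(x)=|x|^{-1}\ \text{ for }|x|\ge\eps^3,\qquad K^\eps(x)=|K^\eps(x)|\,\hat x,\qquad |x|\,|K^\eps(x)|\le\phi(x)\le|x|^{-1}.
\end{equation}
For $(z_1,\dots,z_k)=(X,V)$ we write $x_{ij}=x_i-x_j$, $w_{ij}=v_i-v_j$, $K_{ij}=K^\eps(x_{ij})$, and
\begin{gather*}
H_k:=\sum_{i\le k}h(z_i)+\eps\sum_{i<j\le k}\phi(x_{ij}),\qquad
L_k:=V\cdot\nabla_X+\eps\sum_{i<j\le k}K_{ij}\cdot(\nabla_{v_i}-\nabla_{v_j}),\\
P_k:=\partial_t+L_k-\sigma\Delta_V .
\end{gather*}
We have $H_k\ge k$ and $|V|^2\le2H_k$. Since $L_k$ conserves the energy, $|L_kH_k|\le H_k$.

We also remove the initial configurations of high potential energy. Let $I(x):=\ind_{|x|>\eps}$.

\begin{lem}[Modified initial law]\label{lem_init}
There is a symmetric function $\tilde f^0_N\ge0$ with $\|\tilde f^0_N-f_0^{\otimes N}\|_{L^1}\le C\eps$ whose marginals satisfy, for $k\le N$,
\[
\tilde f^0_k\le C^ke^{-2bH_k},\qquad \int\Big|\tilde f^0_k-f_0^{\otimes k}\prod_{i<j\le k}I(x_{ij})\Big|^3\le C^k\eps^6 .
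\]
\end{lem}

The proof is in Appendix \ref{app_init}. Let $\tilde{\mathbb P}$ be the finite measure on paths given by \eqref{main} with $K^\eps$ in place of $K$ and initial density $\tilde f^0_N$. Its $k$-particle marginals $\tilde f_k(t)$ solve the BBGKY hierarchy
\begin{equation}\label{BBGKY}
P_k\tilde f_k+(1-k\eps)\sum_{i\le k}\dv_{v_i}\cC_i\tilde f_{k+1}=0,\qquad \cC_iu:=\int K^\eps(x_i-x_*)\,u(z_1,\dots,z_k,z_*)\,dz_* .
\end{equation}

Let $H$ be $H_N$ with the exact potential. The generator of \eqref{main} applied to $H$ is at most $(1+3\sigma)H$, and $\mathbb E H\le CN$ at time $0$. So \eqref{main} has a unique global solution, without collisions. If two particles are within distance $\eps^3$, then $H\ge\eps^{-2}$. By the maximal inequality for supermartingales, this happens before time $1$ with probability at most $C\eps$. The law $\mathbb P$ of \eqref{main} on $[0,1]$ therefore satisfies
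\begin{equation}\label{TV}
\|\mathbb P-\tilde{\mathbb P}\|_{TV}\le C\eps,
\end{equation}
which is negligible compared with $\eps\log N$.

The proof of Theorem \ref{thm_main} has three steps.
\begin{itemize}
\item[1.] We build an approximate solution of \eqref{BBGKY} from $f$ and a pair correlation $G$ which follows the full two-body dynamics.
\item[2.] We show that its error is $O(\eps^{21/20})$ in a weighted $L^p$ norm with $3<p<4$. The condition $p>3$ makes $\cC_i$ bounded, and $p<4$ makes the error smaller than $\eps$. The difficult terms contain $\eps\dv_v(K_{ij}\,\cdot)$, and $K\notin L^p$. Since the force is divergence free in $v$, we put the derivative on the approximate solution. The remaining singularity is paid for by a Morawetz estimate, which expresses that encounters are brief.
\item[3.] We show that the particles enter an encounter almost uncorrelated. This determines $G$ near the diagonal, and an explicit integral gives \eqref{landau}.
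\end{itemize}

Several tools come from elsewhere. The $L^q$ estimates on the hierarchy with weights built on the $k$-particle energy are due to Bresch, Jabin and Soler \cite{BJS}; Lemma \ref{lem_apriori} is their bound, adapted to the whole space. Morawetz multipliers for kinetic equations go back to Lions and Perthame \cite{LP}, and summing them over pairs is the device behind the interaction estimate of \cite{CKSTT}. A Morawetz-type estimate was used for mean-field limits by Nam and Nguyen \cite{NN}. The pair factor in our approximate solution is that of Jastrow \cite{Jas}; compare the modulated Gibbs measure of \cite{FW}. Step 3 is a positive commutator argument, as in scattering theory \cite{Mou}.

\section{Notation and basic estimates in weighted spaces}\label{sec_tools}

\noindent\textbf{Weighted spaces.} For $T\le T_0$ we set
\[
\beta(t):=\frac b{30}\Big(1-\frac t{2T}\Big),\qquad \omega_k:=e^{\beta(t)H_k},\qquad t\in[0,T].
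\]
Note that $\omega_{k+1}\ge\omega_k\otimes\omega_1$. The sign $\iint$ denotes integration over $[0,T]\times\R^{6k}$. For a function $u$ of time and $k$ particles,
\[
|u|_{q,a}:=\|u(t)\,\omega_k^a(t)\|_{L^q(\R^{6k})},\qquad \|u\|_{q,a}^q:=\int_0^T|u|_{q,a}^q\,dt .
\]
We always have $2\le q\le24$ and $1\le a\le6$, and we fix
\[
p:=13/4 .
\]

\noindent\textbf{Constants.} The constants $c,C>0$ depend only on $f_0$ and $\sigma$, unless a subscript indicates otherwise. They do not depend on $N$, $k$ or $T$. We decrease $T$ finitely many times, in terms of such constants only. Powers of $k$ are absorbed in $C^k$.

\medskip
$\bullet$ \emph{Convolution inequality.} For $q\ge p$ the conjugate exponent is less than $3/2$. H\"older's inequality gives
\begin{equation}\label{C}\tag{\textbf{C}}
\sup_x\int|K(x-x_*)|\,|u(z_*)|\,dz_*\le C|u|_{q,1},\qquad\text{and hence}\qquad |\cC_iu|_{q,1}\le C|u|_{q,1}
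\end{equation}
for functions of one and of $k+1$ particles respectively.

$\bullet$ \emph{Linearized field.} Let $\cB^\eps$ be $\cB$ with $K^\eps$ in place of $K$. We have $\|\rho_u\|_{L^1\cap L^q}\le C|u|_{q,a}$, $K\in L^1+L^\infty$ and $\|K-K^\eps\|_{L^1}\le C\eps^3$. By Young's inequality and \eqref{freg},
\begin{equation}\label{B}\tag{\textbf{B}}
|\cB^\eps u|_{q,a}\le C|u|_{q,a},\qquad |(\cB-\cB^\eps)u|_{q,a}\le C\eps^3|u|_{q,a}.
\end{equation}

$\bullet$ \emph{Collision weight.} Let $\vartheta_{ij}\in[0,\pi]$ be the angle between $x_{ij}$ and $w_{ij}$, and set
\[
W_{ij}:=\eps|K_{ij}|+\frac{|w_{ij}|^2\sin\vartheta_{ij}}{|x_{ij}|}.
\]
By \eqref{newton}, $W_{ij}\le CH_k/|x_{ij}|$. Moreover
\begin{equation}\label{W}\tag{\textbf{W}}
\sup_{t,z_1}\int\frac{|K_{12}|^2}{W_{12}}\,\frac{dz_2}{\omega_1(z_2)}\le C\log N .
\end{equation}
Indeed, on $\{|x_{12}|\le2\eps\}$ we use $|K_{12}|^2/W_{12}\le\eps^{-1}|x_{12}|^{-2}$, which contributes $O(1)$. Elsewhere we use $|K_{12}|^2/W_{12}\le|x_{12}|^{-3}(|w_{12}|^2\sin\vartheta_{12})^{-1}$. The last factor has uniformly bounded integrals over the unit balls in $v_2$. So $\{|x_{12}|\ge1\}$ contributes $O(1)$ and $\{2\eps<|x_{12}|<1\}$ contributes $O(\log N)$.

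$\bullet$ \emph{Hypoelliptic regularity} (\cite[Theorem 1.3]{Bou}). If $u(t,X,V)$ is supported in a fixed compact set and $(\partial_t+V\cdot\nabla_X)u=\dv_VF+S$, then
\begin{equation}\label{H}\tag{\textbf{H}}
\|u\|_{H^{1/3}_{t,X,V}}\lesssim\|u\|_{L^2}+\|\nabla_Vu\|_{L^2}+\|F\|_{L^2}+\|S\|_{L^2}.
\end{equation}

$\bullet$ \emph{Linear equation.} For fixed $N$ the force in $L_k$ is smooth and bounded. Given $u(0)$, $F=(F_1,\dots,F_k)$ and $S$ in $L^2$, the equation
\begin{equation}\label{linear}
P_ku=\dv_VF+S
\end{equation}
has a unique solution with $u\in C([0,T];L^2)$ and $\nabla_Vu\in L^2$, see \cite[Appendix A]{Deg}. By mollification, it satisfies the chain rule for functions of $u$ with bounded second derivative. All solutions below are of this kind. We measure them by
\[
\cE_{q,a}(u):=\sup_{t\le T}|u|_{q,a}^q+\frac kT\|u\|_{q,a}^q+\iint|u|^{q-2}|\nabla_Vu|^2\omega_k^{aq}+\frac1{k^2}\max_{i<j}\iint W_{ij}\,|u\,\omega_k^{a-1}|^q ,
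\]
the last term being absent for $k=1$.

\begin{lem}[Energy and Morawetz estimates]\label{lem_energy}
If $T$ is small enough, the solution of \eqref{linear} satisfies
\[
\cE_{q,a}(u)\le C\cD,\qquad \cD:=|u(0)|_{q,a}^q+\iint\big(|u|^{q-2}|F|^2+|u|^{q-1}|S|\big)\,\omega_k^{aq}.
\]
Both sides are finite if $|u(0)|_{q,a}$, $\|F\|_{q,a}$ and $\|S\|_{q,a}$ are. The same holds with $\phi$ replaced by $0$.
\end{lem}

\begin{proof}
We drop the index $k$. Let $n_s:=|u|^q\omega^s$ and $\mathsf j:=q|u|^{q-2}u\,(\sigma\nabla_Vu+F)$. The chain rule gives $(\partial_t+L)n_s=\dv_V(\mathsf j\,\omega^s)+\mathsf r_s$, where
\[
\mathsf r_s=s(\beta'H+\beta LH)\,n_s-\Big[s\beta V\cdot\mathsf j+q(q-1)|u|^{q-2}\nabla_Vu\cdot(\sigma\nabla_Vu+F)-q|u|^{q-2}uS\Big]\omega^s .
\]

\emph{Energy.} Take $s=aq$. Since $\beta'=-b/(60T)$, Young's inequality gives
\[
\mathsf r_s\le-\Big(\frac cT-C\Big)Hn_s-c|u|^{q-2}|\nabla_Vu|^2\omega^s+C\big(|u|^{q-2}|F|^2+|u|^{q-1}|S|\big)\omega^s .
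\]
For small $T$, integration bounds the first three terms of $\cE_{q,a}(u)$ by $C\cD$, because $H\ge k$. To justify this, replace $H$ by $H\wedge M$, continue $|u|^q$ quadratically beyond $|u|=M$, and let $M\to\infty$. The truncated inequality, with Young's inequality on its right-hand side, also gives the finiteness statement.

\emph{Multipliers.} Now take $s=(a-1)q$ and $n:=n_s$. Since $H^2\le C\omega$, the first step gives
\[
\sup_t\int Hn+\iint\big(|\mathsf j|\,\omega^s+H|\mathsf r_s|\big)\le C\cD .
\]
Let $m(X,V)$ be locally Lipschitz, with $|m|\le Ck^2H$, $|\nabla_Vm|\le Ck^2$ and $Lm/H$ bounded. Testing the equation for $n$ against $m$, we get
\begin{equation}\label{mult}
\iint n\,Lm\le Ck^2\cD .
\end{equation}

First take $m=\sum_{i<j}\nabla\ell_r(x_{ij})\cdot w_{ij}$, where $\ell_r(x):=(|x|^2+r^2)^{1/2}$ and $r>0$. Then
\[
Lm=\sum_{i<j}w_{ij}\cdot\nabla^2\ell_r(x_{ij})\,w_{ij}+\eps\sum_{i<j}\sum_{l=1}^kK_{ij}\cdot\big(\nabla\ell_r(x_i-x_l)-\nabla\ell_r(x_j-x_l)\big).
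\]
Every term is nonnegative, because $\ell_r$ is convex and $K_{ij}$ is a nonnegative multiple of $x_i-x_j$. The terms $l=i$ and $l=j$ add up to $2\eps|K_{ij}||x_{ij}|/\ell_r(x_{ij})$. Also $\nabla^2\ell_r\ge c/r$ on $\{|x|\le2r\}$. By \eqref{mult} and Fatou's lemma,
\begin{equation}\label{mor1}
\sum_{i<j}\iint\eps|K_{ij}|\,n+\sup_{r>0}\sum_{i<j}\frac1r\iint_{|x_{ij}|\le2r}|w_{ij}|^2n\le Ck^2\cD .
\end{equation}

Next fix a smooth $\zeta:\R_+\to[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For a given pair, whose indices we omit, take $m=-\zeta(|x|/r)\,|w|\,\vartheta$. We have $|\nabla_wm|\le C$ and $w\cdot\nabla_x\vartheta=-|w|\sin\vartheta/|x|$. Hence
\[
Lm\ge\zeta(|x|/r)\frac{|w|^2\sin\vartheta}{|x|}-\frac Cr|w|^2\ind_{|x|\le2r}-C\eps\sum_{i<j}|K_{ij}| .
\]
We conclude from \eqref{mult} and \eqref{mor1} by letting $r\to0$.
\end{proof}

By Young's inequality, the terms of $\cD$ satisfy
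\begin{equation}\label{Y}\tag{\textbf{Y}}
\begin{aligned}
\iint|u|^{q-2}|F|^2\omega_k^{aq}&\le T\,\cE_{q,a}(u)+\sum_i\|F_i\|_{q,a}^q,\\
\iint|u|^{q-1}|S|\,\omega_k^{aq}&\le T\,\cE_{q,a}(u)+\|S\|_{q,a}^q .
\end{aligned}
\end{equation}
For small $T$ the first terms on the right are absorbed. Since $\|u\|^q_{q,a}\le T\cE_{q,a}(u)$, we can also let $F$ and $S$ contain linear terms in $u$ which are bounded for $\|\cdot\|_{q,a}$, when $k\le2$. The equation is then uniquely solvable by contraction, and the same estimate holds. This applies to $E\cdot\nabla_vu=\dv_v(Eu)$ and to $\cB u$. In particular \eqref{lin} has a unique solution with $\cE_{2,1}(g)<\infty$.

\section{Estimates on the BBGKY hierarchy}\label{sec_hierarchy}

The function $f^{\otimes k}$ is too large near the diagonals for the weight $\omega_k$. We correct it with the pair factor
\[
J(x):=\exp\big(-b\eps\,(\phi(x)-\eps^{-1/2})_+\big),\qquad \tau:=1-J,\qquad \bJ_k:=\prod_{i<j\le k}J(x_{ij}).
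\]
Subscripts denote variables: $J_{ij}=J(x_{ij})$, $E_i=E(t,x_i)$, $h_i=h(z_i)$, and so on. We have
\begin{equation}\label{J}\tag{\textbf{J}}
Je^{b\eps\phi}\le e^{b\sqrt\eps},\qquad 0\le\tau(x)\le C\min(1,\eps/|x|)\,\ind_{|x|\le\sqrt\eps}.
\end{equation}
We use the first bound as follows. If $k\le\sqrt N$ and $s\le30$, each factor $J_{ij}$ cancels the potential of the pair $(i,j)$ in $\omega_k^s$, at a total cost $e^{bk^2\sqrt\eps}\le C^k$.

Let $\cP_k:=P_k+\sum_iE_i\cdot\nabla_{v_i}$, and let $\cP_k^0$ be the same operator without the pair forces, so that $\cP^0_kf^{\otimes k}=0$. Then
\begin{equation}\label{conj}
\cP_k(\bJ_k\psi)=\bJ_k\Big(\cP_k^0+\eps\sum_{i<j}D_{ij}\Big)\psi,\qquad D_{ij}:=K_{ij}\cdot\big(\nabla_{v_i}-\nabla_{v_j}+b\,\ind_{|x_{ij}|<\sqrt\eps}\,w_{ij}\big).
\end{equation}
Write $\cB^\eps_i$ for $\cB^\eps$ acting on the variable $z_i$. We define a symmetric function $G(t,z_1,z_2)$, and then $\gamma(t,z)$, by the linear equations
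\begin{gather}
\cP_2(G+J_{12}f^{\otimes2})=\Sigma,\qquad G(0)=(I_{12}-J_{12})f_0^{\otimes2},\label{eqG}\\
\text{where}\quad\Sigma:=-J_{12}(\cB^\eps_1+\cB^\eps_2)G+\eps J_{12}(E_1\cdot\nabla_{v_1}+E_2\cdot\nabla_{v_2})f^{\otimes2},\notag\\
(\cP+\cB^\eps)\gamma=-\dv_v\cC_1G+\eps E\cdot\nabla_vf,\qquad\gamma(0)=0 .\label{eqgamma}
\end{gather}
Let $f^{[i]}$ and $f^{[ij]}$ be the product $f^{\otimes k}$ with the indicated factors omitted. The approximate solution is
\begin{equation}\label{ansatz}
\Psi_k:=\bJ_k\psi_k,\qquad \psi_k:=f^{\otimes k}+\sum_{i}\gamma_if^{[i]}+\sum_{i<j}\frac{G_{ij}}{J_{ij}}f^{[ij]} .
\end{equation}

\begin{prop}\label{prop_error}
If $T$ is small enough, then $\sup_{t\le T}|\tilde f_k-\Psi_k|_{p,1}\le C_k\,\eps^{21/20}$ for every $k$ and all large $N$.
\end{prop}

The proof follows three lemmas.

\begin{lem}[A priori bound on the marginals]\label{lem_apriori}
For $q\in\{p,24\}$ and $k\le N$, $\sup_{t\le T}|\tilde f_k|_{q,1}\le C^k$.
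\end{lem}

\begin{proof}
Let $\cE_k:=\cE_{q,1}(\tilde f_k)$ and $\cE_{N+1}:=0$. By Lemma \ref{lem_energy} and \eqref{C}, these numbers are finite, by downward induction on $k$. Lemmas \ref{lem_init} and \ref{lem_energy}, with \eqref{Y} and \eqref{C}, give
\[
\cE_k\le C_1^k+C_2k\|\tilde f_{k+1}\|_{q,1}^q\le C_1^k+C_2T\,\cE_{k+1}.
\]
If $C_1C_2T\le1/2$, iteration gives $\cE_k\le2C_1^k$.
\end{proof}

\begin{lem}[Bounds on the correctors]\label{lem_corr}
For $q\in\{p,24\}$ we have $\cE_{q,1}(G)+\cE_{q,1}(\gamma)\le C\eps$. Moreover
\[
\cE_{2,6}(G)\le C\eps^2\log N,\qquad \|\cC_1G\|_{2,5}^2+\cE_{2,5}(\gamma)\le C\eps^2\log^2N .
\]
\end{lem}

\begin{proof}
By \eqref{B} and \eqref{J},
\begin{equation}\label{Sigma}
|\Sigma|_{q,a}\le C\|G\,(\omega_1^{\otimes2})^a\|_{L^q}+C\eps\le C|G|_{q,a}+C\eps .
\end{equation}
By \eqref{conj}, the equation for $G$ is $\cP_2G=\Sigma-S$, with
\[
S:=\eps J_{12}D_{12}f^{\otimes2},\qquad |S|\le C\eps|K_{12}|J_{12}\,e^{-b(h_1+h_2)} .
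\]
The remark after \eqref{Y} shows that $G$ exists and that the quantities in the statement are finite for fixed $N$. Since $|I-J|e^{b\eps\phi}\le C\min(1,\eps/|x|)$, we have $|G(0)|^q_{q,a}\le C\eps^2$. Thus
\[
\cE_{q,a}(G)\le C\eps^2+C\iint|G|^{q-1}|S|\,\omega_2^{aq}.
\]
For $a=1$, H\"older's inequality and \eqref{J} bound the last integral by
\[
C\Big(\iint\eps|K_{12}||G|^q\Big)^{1-1/q}\Big(\iint\eps|K_{12}|e^{-c(h_1+h_2)}\Big)^{1/q}\le C\eps^{1/q}\,\cE_{q,1}(G)^{1-1/q}.
\]
For $(q,a)=(2,6)$, by \eqref{W}, it is at most
\[
\Big(\iint W_{12}G^2\omega_2^{10}\Big)^{1/2}\Big(\iint\frac{S^2}{W_{12}}\,\omega_2^{14}\Big)^{1/2}\le C\eps\sqrt{\log N}\;\cE_{2,6}(G)^{1/2}.
\]
This proves the bounds on $G$. The Cauchy--Schwarz inequality in $z_2$ and \eqref{W} give
\[
\|\cC_1G\|_{2,5}^2\le C\log N\iint W_{12}G^2\omega_2^{10}\le C\eps^2\log^2N,
\]
and \eqref{C} gives $\|\cC_1G\|^q_{q,1}\le C\eps$ for $q\in\{p,24\}$. The bounds on $\gamma$ follow from Lemma \ref{lem_energy} applied to \eqref{eqgamma}.
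\end{proof}

In particular, by \eqref{J}, for $q\in\{p,24\}$, $k\le\sqrt N$ and $t\le T$,
\begin{equation}\label{Psibound}
|\Psi_k|_{q,1}\le C^k,\qquad |\Psi_k-\bJ_kf^{\otimes k}|_{q,1}\le C^k\eps^{1/q}.
\end{equation}

\begin{lem}[Consistency of the approximate solution]\label{lem_cons}
For $k+1\le\sqrt N$,
\[
P_k\Psi_k+(1-k\eps)\sum_i\dv_{v_i}\cC_i\Psi_{k+1}=\sum_i\dv_{v_i}\Phi_i+\sum_{i<j}S_{ij},
\]
where
\[
\|\Phi_i\|_{p,1}^p\le C^k\eps^4,\qquad \iint\frac{S_{ij}^2}{W_{ij}}\,\omega_k^{2p}\le C^k\eps^4\log^3N .
\]
Moreover $|\tilde f_k(0)-\Psi_k(0)|_{p,1}^p\le C^k\eps^4$.
\end{lem}

\begin{proof}
\emph{Step 1: the integral term.} From \eqref{J} we obtain
\begin{equation}\label{tau}
\|\tau\|_{L^p}+\|K\tau\|_{L^1}+\||K|\star\tau\|_{L^\infty}\le C\eps^{3/p},\qquad
\||K|\star\tau\|_{L^p}+\int|x|\,|K|\,\tau\,dx\le C\eps^{4/p}.
\end{equation}
The second and third quantities are in fact $O(\eps\log N)$, and the last one is $O(\eps^{3/2})$. For the fourth, the Hardy--Littlewood--Sobolev inequality with $1/s=1/p+1/3$ gives the bound $C\|\tau\|_{L^s}\le C\eps^{1+3/(2p)}$.

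With $*$ denoting particle $k+1$, and $j,l$ running over $\{1,\dots,k\}$,
\begin{equation}\label{split}
\Psi_{k+1}=\Psi_kf_*\prod_lJ_{l*}+\bJ_kf^{\otimes k}\gamma_*\prod_lJ_{l*}+\bJ_k\sum_jf^{[j]}G_{j*}\prod_{l\ne j}J_{l*}.
\end{equation}
We claim that replacing the three products by $1$, and $K^\eps\star\rho_f$ by $E$, changes $\cC_i\Psi_{k+1}$ by at most $C^k\eps^{4/p}$ in the norm $|\cdot|_{p,1}$. We use $0\le1-\prod J_{l*}\le\sum\tau_{l*}$.
\begin{itemize}
\item[-] The first term changes by $\Psi_k\,\delta_i$, where $\delta_i:=\int K_{i*}f_*\prod_lJ_{l*}\,dz_*-E_i$. Since $K^\eps\tau$ is odd and $\rho_f$ is Lipschitz,
\[
|\delta_i|\le C\eps^3+C\int|x||K|\tau\,dx+C\sum_{l\ne i}(|K|\star\tau)(x_{il}).
\]
For $\bJ_kf^{\otimes k}\delta_i$ we use the second bound in \eqref{tau}. For $(\Psi_k-\bJ_kf^{\otimes k})\delta_i$ we use $|\delta_i|\le Ck\eps^{3/p}$ and \eqref{Psibound}.
\item[-] For the second term we must bound $\int|K_{i*}|\tau_{l*}|\gamma_*|\,dz_*$. If $l=i$, we use Young's inequality in $x_i$ with the kernel $K\tau$. If $l\ne i$, we first take the $L^p$ norm in $x_l$, by Minkowski's inequality, and then use \eqref{C}. In both cases the result is at most $C^k\eps^{3/p}|\gamma|_{p,1}\le C^k\eps^{4/p}$.
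\item[-] For the third term we have $l\ne j$. The same argument applies to $G(z_j,\cdot)$ for fixed $z_j$, and gives $C^k\eps^{3/p}|G|_{p,1}\le C^k\eps^{4/p}$.
\end{itemize}
This proves the claim. After these replacements, $\cC_i\Psi_{k+1}$ differs from $E_i\bJ_kf^{\otimes k}$ by at most $C^k\eps^{1/p}$, by \eqref{C} and Lemma \ref{lem_corr}. Since $\eps^{1+1/p}\le\eps^{4/p}$, we obtain
\begin{gather*}
(1-k\eps)\,\cC_i\Psi_{k+1}=E_i\Psi_k+\bJ_k\Xi_i+\Phi_i,\qquad \sup_t|\Phi_i|_{p,1}\le C^k\eps^{4/p},\\
\Xi_i:=\big((K^\eps\star\rho_\gamma)(x_i)-k\eps E_i\big)f^{\otimes k}+\sum_jf^{[j]}\int K_{i*}G_{j*}\,dz_* .
\end{gather*}

\emph{Step 2: cancellations.} Separating $j=i$ from $j\ne i$, and writing $k=1+(k-1)$, we find
\begin{align*}
\sum_i\dv_{v_i}\Xi_i={}&\sum_i\big(\cB^\eps\gamma+\dv_v\cC_1G-\eps E\cdot\nabla_vf\big)_if^{[i]}-\sum_{i<j}\frac{\Sigma_{ij}}{J_{ij}}f^{[ij]}\\
={}&-\sum_i(\cP\gamma)_if^{[i]}-\sum_{i<j}\Big[(\cP_2^0+\eps D_{12})\Big(\frac G{J_{12}}+f^{\otimes2}\Big)\Big]_{ij}f^{[ij]} .
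\end{align*}
The second line uses \eqref{eqgamma}, \eqref{eqG} and \eqref{conj}. Applying \eqref{conj} to $\psi_k$, we get
\[
\cP_k\Psi_k+\bJ_k\sum_i\dv_{v_i}\Xi_i=\sum_{i<j}S_{ij},\qquad
S_{ij}:=\eps\,\bJ_kD_{ij}\Big(\sum_l\gamma_lf^{[l]}+\sum_{\substack{l<m\\ (l,m)\ne(i,j)}}\frac{G_{lm}}{J_{lm}}f^{[lm]}\Big).
\]
This is the stated identity. In each term of $S_{ij}$, at least one of the variables $z_i,z_j$ is not an argument of $\gamma$ or $G$, so it carries a factor $f$ or $\nabla_vf$. We bound the pair factors by \eqref{J} and integrate $|K_{ij}|^2/W_{ij}$ in that variable by \eqref{W}. The operator $D_{ij}$ puts at most one velocity derivative or one power of the velocity on $\gamma$ or $G$. Since $p<5$,
\[
\iint\frac{S_{ij}^2}{W_{ij}}\,\omega_k^{2p}\le C^k\eps^2\log N\,\big(\cE_{2,5}(\gamma)+\cE_{2,6}(G)\big)\le C^k\eps^4\log^3N .
\]

\emph{Step 3: the initial error.} Let $d:=\tilde f_k(0)-\Psi_k(0)$, and let $e,e'$ run over the pairs. Then
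\[
\Psi_k(0)=f_0^{\otimes k}\Big(\prod_eJ_e+\sum_e(I_e-J_e)\prod_{e'\ne e}J_{e'}\Big).
\]
By Taylor's formula, the bracket differs from $\prod_eI_e$ by at most $\sum_{e\ne e'}|I_e-J_e||I_{e'}-J_{e'}|$. Since $\|I-J\|_{L^3}^3\le C\eps^3\log N$, Lemma \ref{lem_init} gives $\int|d|^3\le C^k\eps^6\log^2N$. By Lemma \ref{lem_init} and \eqref{J} we also have $|d|\,\omega_k^{13}\le C^k$. Hence $|d\,\omega_k|^p=|d|^3(|d|\,\omega_k^{13})^{1/4}\le C^k|d|^3$, and the last assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_error}]
Let $d_k:=\tilde f_k-\Psi_k$, $\cE_k:=\cE_{p,1}(d_k)$ and $k\le k_0:=\lfloor\sqrt N\rfloor-1$. By Lemma \ref{lem_apriori} and \eqref{Psibound},
\begin{equation}\label{crude}
\sup_t\big(|d_k|_{p,1}+|d_k|_{24,1}\big)\le C^k,\qquad k\le k_0+1 .
\end{equation}
The function $d_k$ solves \eqref{linear} with $F_i=-(1-k\eps)\cC_id_{k+1}-\Phi_i$ and $S=-\sum S_{ij}$. For fixed $N$ the kernel $K^\eps$ is bounded, so $S\omega_k^p\in L^2$. With \eqref{crude}, Lemma \ref{lem_energy} shows that $\cE_k<\infty$. Together with \eqref{Y}, \eqref{C} and Lemma \ref{lem_cons}, it gives
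\[
\cE_k\le C^k\eps^4+Ck\|d_{k+1}\|_{p,1}^p+C^k\eps^2\log^{3/2}N\;\max_{i<j}\Big(\iint W_{ij}|d_k|^{2p-2}\Big)^{1/2}.
\]
We have $2p-2=\frac67p+\frac17\cdot12$. Since $W_{ij}\le CH_k/|x_{ij}|$, the bound \eqref{crude} yields
\[
\iint W_{ij}|d_k|^{12}\le\|W_{ij}\,\omega_k^{-12}\|_{L^2}\,\|d_k\|_{24,1}^{12}\le C^k .
\]
So $\iint W_{ij}|d_k|^{2p-2}\le C^k\cE_k^{6/7}$ by H\"older's inequality. By Young's inequality, the last term in the bound for $\cE_k$ is then at most $\frac12\cE_k+C^k(\eps^2\log^{3/2}N)^{7/4}$. As $21p/20<7/2$,
\[
\cE_k\le C_1^k\,\eps^{21p/20}+C_2k\|d_{k+1}\|_{p,1}^p .
\]
The last term is at most $C_2T\cE_{k+1}$ if $k<k_0$. For $k=k_0$ it is at most $C_1^{k_0}$ by \eqref{crude}, after increasing $C_1$. If $C_1C_2T\le1/2$, iteration gives
\[
\cE_k\le2C_1^k\,\eps^{21p/20}+C_1^k\,2^{-(k_0-k)} .
\]
For fixed $k$, the second term is smaller than any power of $\eps$.
\end{proof}

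\section{From the two-particle equation to the Landau operator}\label{sec_landau}

It remains to find the limit of the flux $\cC_1G$ in \eqref{eqgamma}. In this section $x=x_{12}$, $w=w_{12}$ and $\vartheta=\vartheta_{12}$. The constant $C_\eta$ may depend on a parameter $\eta\in(0,1)$, and limits are taken as $N\to\infty$ for fixed $\eta$. We first improve the $L^2$ bound of Lemma \ref{lem_corr}.

\begin{lem}[Damping of the correlations]\label{lem_damp}
We have $\iint|G\,\omega_1^{\otimes2}|^2=o(\eps^2\log N)$.
\end{lem}

\begin{proof}
Let $U_N:=G/(\eps\sqrt{\log N})$, so that $\cE_{2,6}(U_N)\le C$. We first show that $(U_N\,\omega_1^{\otimes2})$ is relatively compact in $L^2$.

On compact subsets of $(0,T)\times\{x\ne0\}$, this follows from \eqref{eqG} and \eqref{H} after multiplication by a cutoff. The bound on $\sup_t|U_N|_{2,6}$ controls the times near $0$ and $T$ and the large values of $(X,V)$. It remains to consider $\{|x|<r\}$ inside a ball in $(X,V)$. Where $|w|^2\sin\vartheta\ge\sqrt r$ we have $W_{12}\ge r^{-1/2}$, so this part contributes at most $C\sqrt r$ to $\iint U_N^2$. The remaining set of velocities has a measure which tends to $0$ with $r$, uniformly in $X$. Its contribution is small uniformly in $N$, because $U_N$ is bounded in $L^2_{t,X}H^1_V\subset L^2_{t,X}L^3_V$. This proves compactness.

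Let $U$ be a limit point. We divide \eqref{eqG} by $\eps\sqrt{\log N}$ and pass to the limit. The terms containing $f^{\otimes2}$ are $O(1/\sqrt{\log N})$ in $L^1$, and $U_N(0)\to0$ in $L^2$. On bounded sets,
\[
\iint\eps|K_{12}||U_N|\le\Big(\iint W_{12}U_N^2\Big)^{1/2}\Big(\iint\eps|K_{12}|\Big)^{1/2}\longrightarrow0 .
\]
Hence $(\cP_2^0+\cB_1+\cB_2)U=0$ and $U(0)=0$. The weighted $L^2$ bounds on $U_N$ and $\nabla_VU_N$ pass to the limit. Lemma \ref{lem_energy} with $\phi=0$ gives $\cE_{2,1}(U)\le CT\cE_{2,1}(U)<\infty$, so $U=0$ for small $T$.
\end{proof}

Let $\nu(x,w):=|w|-\hat x\cdot w=|w|(1-\cos\vartheta)$, and define
\begin{equation}\label{Gamma}
\Gamma(x,w):=\frac{\hat x-\hat w}{|x|\,\nu(x,w)}=\frac1{|w|}\nabla_x\log(|x|-x\cdot\hat w),\qquad A:=(\nabla_{v_1}-\nabla_{v_2})f^{\otimes2}.
\end{equation}
Since $w\cdot\nabla_x\log(|x|-x\cdot\hat w)=-|w|/|x|$, we have $w\cdot\nabla_x\Gamma=K$. In fact $\Gamma=\int_0^\infty K(x-sw)\,ds$ is the impulse received along a straight incoming line. It is singular in the outgoing direction $\vartheta=0$. With $\zeta$ as in the proof of Lemma \ref{lem_energy}, set
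\[
R:=G-\tau_{12}f^{\otimes2}+\eps\,\zeta(|x|/\eps)\,\Gamma\cdot A,\qquad \Omega_\eta:=\{|w|\sin\vartheta\ge\eta,\ |w|\le1/\eta\}.
\]

\begin{lem}[Correlations away from the outgoing direction]\label{lem_in}
We have $\displaystyle\iint_{\Omega_\eta}\frac{R^2}{|x|}=o(\eps^2\log N)$.
\end{lem}

\begin{proof}
By \eqref{eqG}, $\cP_2(G-\tau_{12}f^{\otimes2})=\Sigma-\eps K_{12}\cdot A$. On $\{\nu\ge\eta^3/8\}$, the function $\Gamma$ and its first two derivatives in $w$ are bounded by $C_\eta/|x|$. Also $\cP_2^0A=-(\nabla_{x_1}-\nabla_{x_2})f^{\otimes2}$, and $K_{12}=K(x)$ for $|x|\ge\eps$. So on this set
\[
\cP_2R=\Sigma+S'+S'',
\]
where, with $\zeta=\zeta(|x|/\eps)$,
\[
S':=-\eps(1-\zeta)K_{12}\cdot A+\eps\,(w\cdot\nabla_x\zeta)\,\Gamma\cdot A+\eps^2\zeta\,K_{12}\cdot(\nabla_{v_1}-\nabla_{v_2})(\Gamma\cdot A),
\]
and $S''$ collects the term with $\cP_2^0A$ and the other terms with velocity derivatives of $\Gamma$. By \eqref{freg},
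\[
|S'|\le C_\eta\,\eps|K_{12}|\min(1,\eps/|x|)\,e^{-b(h_1+h_2)},\qquad |S''|\le C_\eta\,\eps|x|^{-1}e^{-b(h_1+h_2)} .
\]

The function $\nu$ decreases along the two-body flow:
\[
-L_2\nu=\Lambda:=\frac{|w|^2\sin^2\vartheta}{|x|}+2\eps|K_{12}|(1-\cos\vartheta)\ge0 .
\]
Let $\chi:=(\nu-\eta^3/4)_+$, so that $\chi\le2|w|$ and $|\nabla_V\chi|\le C$. We test the equation for $R$ against $\chi^2R$. The singularity of $\chi$ at $x=0$ is removed by a cutoff $\zeta(|x|/r)$. Its error is at most $Cr^{-1}\iint_{|x|\le2r}|w|^3R^2$, which tends to $0$ with $r$ because $\|G\|_{24,1}<\infty$. Using $\int\chi^2R\,\Delta_VR\le\int R^2|\nabla_V\chi|^2$, we obtain
\[
\iint\chi\Lambda R^2\le\frac12\int\chi^2R(0)^2+C\iint_{\chi>0}(1+|w|^2)\big(R^2+\Sigma^2+|S''|^2\big)+\iint\chi^2|R|\,|S'| .
\]
The first term on the right is at most $C_\eta\eps^2$. By \eqref{J} and \eqref{Sigma}, the second is at most $C_\eta\eps^2+C\iint|G\,\omega_1^{\otimes2}|^2$. Since $\chi/\Lambda\le|w|/(2\eps|K_{12}|)$, the third is at most
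\[
\frac12\iint\chi\Lambda R^2+C_\eta\,\eps\int|K|\min(1,\eps/|x|)^2dx\le\frac12\iint\chi\Lambda R^2+C_\eta\eps^2 .
\]
Lemma \ref{lem_damp} now gives $\iint\chi\Lambda R^2=o(\eps^2\log N)$. On $\Omega_\eta$ we have $\nu\ge\frac12|w|\sin^2\vartheta\ge\eta^3/2$, hence $\chi\Lambda\ge\eta^5/(4|x|)$.
\end{proof}

\begin{prop}[The collision flux]\label{prop_flux}
We have $\big\|(\eps\log N)^{-1}\cC_1G+\cQ(f)\big\|_{2,1}\to0$.
\end{prop}

\begin{proof}
By Lemma \ref{lem_corr}, the sequence is bounded for $\|\cdot\|_{2,5}$. It therefore suffices to prove convergence in $L^2([0,T]\times\mathcal K)$ for each compact set $\mathcal K\subset\R^6$. All errors below are measured in this space. Let $\Omega:=\Omega_\eta\cap\{2\eps<|x|<1\}$.

\emph{Outside $\Omega$.} By the proof of \eqref{W} and dominated convergence, the integral in \eqref{W} restricted to $\Omega^c$ is at most $C+c(\eta)\log N$ for $z_1\in\mathcal K$, where $c(\eta)\to0$ as $\eta\to0$. By the Cauchy--Schwarz inequality and Lemma \ref{lem_corr}, the norm of $\int_{\Omega^c}K_{12}G\,dz_2$ is at most
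\[
C\eps\sqrt{\log N}\,\big(1+c(\eta)\log N\big)^{1/2}.
\]

\emph{Inside $\Omega$.} Here $G=R+\tau_{12}f^{\otimes2}-\eps\,\Gamma\cdot A$. For the first term,
\[
\Big|\int_\Omega K_{12}R\,dz_2\Big|^2\le\int_\Omega\frac{dz_2}{|x|^3}\int_\Omega\frac{R^2}{|x|}\,dz_2\le C_\eta\log N\int_{\Omega_\eta}\frac{R^2}{|x|}\,dz_2 ,
\]
so its contribution is $o(\eps\log N)$ by Lemma \ref{lem_in}. The second term contributes $O(\eps)$, because $K\tau$ is odd, $\Omega$ is invariant under $x\mapsto-x$, and $f$ is Lipschitz. In the third term we replace $x_2$ by $x_1$ in $A$, at a cost $C_\eta\eps$. As $K\otimes\Gamma$ is homogeneous of degree $-3$ in $x$, what is left equals
\begin{equation}\label{radial}
-\eps\log\frac1{2\eps}\int_{\R^3}\Big(\int_{\mathbb S^2}\ind_{\Omega_\eta}\,\hat x\otimes\Gamma(\hat x,w)\,d\hat x\Big)A\big|_{x_2=x_1}\,dv_2 .
\end{equation}

\emph{The angular integral.} Since $|\Gamma(\hat x,w)|=(|w|\sin(\vartheta/2))^{-1}$, dominated convergence removes $\ind_{\Omega_\eta}$ from \eqref{radial} as $\eta\to0$. The matrix
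\[
\int_{\mathbb S^2}\hat x\otimes\Gamma(\hat x,w)\,d\hat x=\frac1{|w|}\int_{\mathbb S^2}\frac{\hat x\otimes(\hat x-\hat w)}{1-\cos\vartheta}\,d\hat x
\]
commutes with the isometries which fix $w$. Its eigenvalue along $w$ is $-|w|^{-1}\int_{\mathbb S^2}\cos\vartheta\,d\hat x=0$. Its eigenvalue on $w^\perp$ is
\[
\frac1{2|w|}\int_{\mathbb S^2}\frac{\sin^2\vartheta}{1-\cos\vartheta}\,d\hat x=\frac1{2|w|}\int_{\mathbb S^2}(1+\cos\vartheta)\,d\hat x=\frac{2\pi}{|w|}.
\]
So this matrix is $\mathsf a(w)$. We conclude by letting $N\to\infty$ and then $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
The function $u:=\gamma/(\eps\log N)-g$ vanishes at $t=0$ and solves
\[
(\cP+\cB^\eps)u=-\dv_v\Big(\frac{\cC_1G}{\eps\log N}+\cQ(f)-\frac{Ef}{\log N}\Big)+(\cB-\cB^\eps)g .
\]
By Lemma \ref{lem_energy}, \eqref{B} and Proposition \ref{prop_flux}, $\sup_t|u|_{2,1}\to0$.

For fixed $k$ the weighted norms dominate the $L^1$ norm. In \eqref{ansatz}, the terms containing $G$ are $O(\eps\sqrt{\log N})$ in $L^1$, by Lemma \ref{lem_corr}. In the other terms we can replace $\bJ_k$ by $1$, since $\|\tau\|_{L^1}\le C\eps^2$. Hence, uniformly in $t\le T$,
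\[
\Big\|\Psi_k-f^{\otimes k}-\eps\log N\sum_ig_if^{[i]}\Big\|_{L^1}=o(\eps\log N).
\]
By \eqref{TV} and Proposition \ref{prop_error}, $\|f_{N,k}-\Psi_k\|_{L^1}\le C_k\eps$. The theorem follows.
\end{proof}

\section{Consequences for the particle system}\label{sec_cons}

We now prove Theorem \ref{thm_cons}.

\subsection{The exact rate of propagation of chaos}
The limit in (i) is the case $k=1$ of Theorem \ref{thm_main}. For $\varphi\in C_c^\infty(\R^6)$, equation \eqref{lin} gives $\langle g(t),\varphi\rangle=t\langle Q(f_0),\varphi\rangle+o(t)$ as $t\to0$. So if $Q(f_0)\not\equiv0$, then $g(t)\ne0$ for all small $t>0$. This proves (i).

As an example, let $f_0=\rho(x)M(v)$, where $M$ is a centered Gaussian density whose covariance $\Theta$ is not a multiple of the identity. With $w=v-v_*$,
\[
\int Q(f_0)\log M\,dv=-\frac{\rho(x)^2}2\int_{\R^6}\Theta^{-1}w\cdot\mathsf a(w)\,\Theta^{-1}w\;M(v)M(v_*)\,dv\,dv_* ,
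\]
which is negative where $\rho>0$. For such a plasma, with unequal temperatures in two directions, the rate is exactly $\log N/N$.

\subsection{Gaussian fluctuations}
After an integration by parts in $v'$, the integral in \eqref{backward} is a bounded operator on $C_b^3(\R^6)$, by \eqref{freg}. So \eqref{backward} has a solution which is bounded in $C_b^3$. Set $K(0):=0$ and $\kappa_s(z,z'):=K(x-x')\cdot\nabla_v\varphi_s(z)$. It\^o's formula gives
\begin{equation}\label{ito}
\langle\mu^N_t-f(t),\varphi_t\rangle=\langle\mu^N_0-f_0,\varphi_0\rangle+M_t+\int_0^tY_s\,ds,\qquad Y_s:=\big\langle(\mu^N_s-f(s))^{\otimes2},\kappa_s\big\rangle,
\end{equation}
where $M$ is a continuous martingale with $N\langle M\rangle_t=2\sigma\int_0^t\langle\mu^N_s,|\nabla_v\varphi_s|^2\rangle\,ds$.

The last quantity is bounded. By Theorem \ref{thm_main} with $k=2$, it converges in probability to the same expression with $f(s)$ in place of $\mu^N_s$. For real $\xi$, the variable $\exp(\mathrm i\xi\sqrt NM_t+\xi^2N\langle M\rangle_t/2)$ has expectation $1$ given the initial data. With the classical central limit theorem at time $0$, this shows that the first two terms in \eqref{ito}, multiplied by $\sqrt N$, have the stated Gaussian limit. By \eqref{TV}, it remains to prove that $\tilde{\mathbb E}|Y_s|=o(\sqrt\eps)$ uniformly in $s$.

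Let $\bar\kappa$ be $\kappa_s$ symmetrized and centered in each variable with respect to $f(s)$. Then
\[
Y_s=\eps^2\sum_{i\ne j}\bar\kappa(Z^i_s,Z^j_s)+O(\eps).
\]
Split $K$ at the radius $r:=\eps^{2/3}$, and write $\bar\kappa=\kappa^<+\kappa^>$ accordingly. Both parts are symmetric and centered, and
\[
|\kappa^<|\le C(r+|K|\ind_{|x-x'|\le r}),\qquad |\kappa^>|\le C(1+|K|\ind_{|x-x'|>r}).
\]
Lemma \ref{lem_apriori} with $q=24$ and H\"older's inequality give
\[
\int|\kappa^<|\,\tilde f_2\le Cr^{7/8}=C\eps^{7/12},\qquad \int|\kappa^>|^2\tilde f_2\le Cr^{-9/8}=C\eps^{-3/4}.
\]
The first bound disposes of $\kappa^<$. The second moment of the part with $\kappa^>$ is at most
\begin{equation}\label{second}
\Big|\int\kappa^>_{12}\kappa^>_{34}\,\tilde f_4\Big|+4\eps\Big|\int\kappa^>_{12}\kappa^>_{13}\,\tilde f_3\Big|+2\eps^2\int|\kappa^>|^2\tilde f_2 .
\end{equation}

We expand $\bJ_k$ in \eqref{ansatz}. By Proposition \ref{prop_error}, Lemma \ref{lem_corr} and \eqref{tau}, for $k=3,4$,
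\[
\tilde f_k=f^{\otimes k}+\sum_i\gamma_if^{[i]}+\sum_{i<j}(G-\tau_{12}f^{\otimes2})_{ij}f^{[ij]}+O(\eps^{21/20})
\]
in the norm $\|\cdot\,\omega_1^{\otimes k}\|_{L^p}$, and the two sums are $O(\eps^{1/p})$ in that norm. As in \eqref{C}, the functions $\kappa^>_{12}\kappa^>_{34}$ and $\kappa^>_{12}\kappa^>_{13}$ are bounded in the dual norm. By centering, all the explicit terms vanish against $\kappa^>_{12}\kappa^>_{34}$, and $f^{\otimes3}$ vanishes against $\kappa^>_{12}\kappa^>_{13}$. So \eqref{second} is $O(\eps^{21/20})$. Thus $\tilde{\mathbb E}|Y_s|=O(\eps^{21/40})$, which proves (ii).\qed

\appendix

\section{The limit equation}\label{app_limit}

We give the standard argument for \eqref{freg}. Let $b(t):=b\,(2-t/(2T_0))$ and
\[
\mathcal N_n(u(t)):=\sum_{|\alpha|\le n}\|e^{b(t)h}\partial^\alpha u(t)\|_{L^\infty}.
\]
Consider a given field $E$ whose derivatives up to order $5$ are bounded by $M$. For the corresponding operator $\cP$,
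\[
\cP e^{-b(t)h}\ge\Big(\frac b{2T_0}-C_M\Big)h\,e^{-b(t)h}\ge0
\]
if $T_0$ is small. The commutator $[\partial^\alpha,\cP]$ has order $|\alpha|$ and bounded coefficients. By the maximum principle and Gronwall's lemma, the solution of $\cP u=0$ with datum $f_0$ satisfies $\mathcal N_5(u(t))\le e^{C_Mt}\mathcal N_5(f_0)$.

Conversely, $\|\partial^\alpha(K\star\rho_u)\|_{L^\infty}\le C\mathcal N_{|\alpha|}(u)$. So the Picard iterates for \eqref{VPFP} are bounded for $\mathcal N_5$ if $M$ is large and $T_0$ is small. The difference of two iterates solves the same linear equation with a source $(E'-E)\cdot\nabla_vu$. The iteration is therefore a contraction for $\mathcal N_0$ when $T_0$ is small. Its limit satisfies \eqref{freg}.

\section{The modified initial law}\label{app_init}

\begin{proof}[Proof of Lemma \ref{lem_init}]
Probabilities refer to $f_0^{\otimes N}$. Let $\xi_{ij}:=\min(1,\eps/|x_{ij}|)$ and, for a constant $M$,
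\[
\mathcal S:=\{|x_{ij}|>\eps\ \text{ for all }i<j\},\qquad \mathcal A:=\Big\{\sum_{j\ne i}\xi_{ij}\le M\ \text{ for all }i\Big\}.
\]
Since $\rho_{f_0}$ is bounded, $\mathbb P(\mathcal S^c)\le CN^2\eps^3=C\eps$. For $\xi\in[0,1]$ we have $N^\xi\le1+\xi\log N+N\xi^2$. Hence $\mathbb E[N^{\xi_{ij}}\mid x_i]\le1+C\eps\log N$, and Markov's inequality gives $\mathbb P(\mathcal A^c)\le N^{1+C-M}$. We choose $M$ so that this is at most $\eps^6$, and set
\[
\tilde f^0_N:=f_0^{\otimes N}\,\ind_{\mathcal S\cap\mathcal A}/\mathbb P(\mathcal S).
\]
Then $\|\tilde f^0_N-f_0^{\otimes N}\|_{L^1}\le C\eps$ and $\tilde f^0_k\le2f_0^{\otimes k}$. Where $\tilde f^0_k>0$ we have $\eps\sum_{i<j\le k}\phi(x_{ij})\le Mk$. This gives the pointwise bound.

Removing $\ind_{\mathcal A}$ changes $\tilde f^0_k$ by at most $2\eps^6$ in $L^1$ and by at most $C^k$ in $L^\infty$. Let $\pi_k$ be the probability that the last $N-k$ particles are at mutual distances larger than $\eps$. There are at most $kN$ pairs involving one of the first $k$ particles. Therefore
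\[
\mathbb P(\mathcal S)=\pi_k+O(k\eps^2),\qquad \mathbb P(\mathcal S\mid z_1,\dots,z_k)=\big(\pi_k+O(k\eps^2)\big)\prod_{i<j\le k}I(x_{ij}),
\]
uniformly in $z_1,\dots,z_k$. The $k$-th marginal of $f_0^{\otimes N}\ind_{\mathcal S}/\mathbb P(\mathcal S)$ is thus $(1+O(k\eps^2))f_0^{\otimes k}\prod I(x_{ij})$. The bound in $L^3$ follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BPS} A.~V. Bobylev, M.~Pulvirenti and C.~Saffirio, \emph{From particle systems to the Landau equation: a consistency result}, Comm. Math. Phys. 319 (2013).

\bibitem{Bog} N.~N. Bogolyubov, \emph{Problems of a dynamical theory in statistical physics}, Gostekhizdat, 1946.

\bibitem{Bou} F.~Bouchut, \emph{Hypoelliptic regularity in kinetic equations}, J. Math. Pures Appl. 81 (2002).

\bibitem{BDJ} D.~Bresch, M.~Duerinckx and P.-E. Jabin, \emph{A duality method for mean-field limits with singular interactions}, arXiv:2402.04695.

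\bibitem{BJS} D.~Bresch, P.-E. Jabin and J.~Soler, \emph{A new approach to the mean-field limit of Vlasov--Fokker--Planck equations}, arXiv:2203.15747.

\bibitem{CJM} P.-E. Chaudru de Raynal, J.-F. Jabir and S.~Menozzi, \emph{Multidimensional stable driven McKean--Vlasov SDEs with distributional interaction kernel: critical thresholds and related models}, arXiv preprint, 2023.

\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. 57 (2004).

\bibitem{Deg} P.~Degond, \emph{Global existence of smooth solutions for the Vlasov--Fokker--Planck equation in 1 and 2 space dimensions}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

\bibitem{Due} M.~Duerinckx, \emph{On the size of chaos via Glauber calculus in the classical mean-field dynamics}, Comm. Math. Phys. 382 (2021).

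\bibitem{DJ1} M.~Duerinckx and P.-E. Jabin, \emph{Correlation estimates for Brownian particles with singular interactions}, arXiv preprint, 2025.

\bibitem{DJ2} M.~Duerinckx and P.-E. Jabin, \emph{A duality method for mean-field limits with singular interactions: The 2D Vlasov--Poisson equation and fluctuations}, arXiv:2608.04104.

\bibitem{FW} X.~Feng and Z.~Wang, \emph{Modulated Gibbs measure and mean-field limit for 3D Vlasov--Poisson--Fokker--Planck equations}, arXiv:2609.08640.

\bibitem{HZZ} Z.~Hao, X.~Zhang and X.~Zhao, \emph{Quantitative propagation of chaos and fluctuations for kinetic McKean--Vlasov SDEs with singular interaction kernels}, arXiv:2607.13379.

\bibitem{HR} E.~Hess-Childs and K.~Rowan, \emph{Higher-order propagation of chaos in $L^2$ for interacting diffusions}, Probab. Math. Phys. 6 (2025).

\bibitem{Jas} R.~Jastrow, \emph{Many-body problem with strong forces}, Phys. Rev. 98 (1955).

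\bibitem{JW} N.~Jiang and J.~Wu, \emph{Quantitative propagation of chaos in total variation for unregularized Vlasov--Riesz--Fokker--Planck systems}, arXiv:2609.23709.

\bibitem{Lac} D.~Lacker, \emph{Hierarchies, entropy, and quantitative propagation of chaos for mean field diffusions}, Probab. Math. Phys. 4 (2023).

\bibitem{Lan} L.~D. Landau, \emph{Die kinetische Gleichung f\"ur den Fall Coulombscher Wechselwirkung}, Phys. Z. Sowjetunion 10 (1936).

\bibitem{LP} P.-L. Lions and B.~Perthame, \emph{Lemmes de moments, de moyenne et de dispersion}, C. R. Acad. Sci. Paris S\'er. I 314 (1992).

\bibitem{Mou} E.~Mourre, \emph{Absence of singular continuous spectrum for certain self-adjoint operators}, Comm. Math. Phys. 78 (1981).

\bibitem{NN} P.~T. Nam and T.~T. Nguyen, \emph{Propagation of chaos with singular potentials: A weighted duality approach}, arXiv:2611.25687.

\bibitem{Win} R.~Winter, \emph{Convergence to the Landau equation from the truncated BBGKY hierarchy in the weak-coupling limit}, J. Differential Equations 283 (2021).

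\bibitem{VP} \emph{The mean-field limit for the three-dimensional Coulomb system with independent initial data}, arXiv:2612.42283.

\bibitem{UT} \emph{Uniform-in-time propagation of chaos for the three-dimensional repulsive Vlasov--Poisson--Fokker--Planck system}, arXiv:2612.26355.

\end{thebibliography}

\end{document}
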